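\documentclass[12pt]{amsart}

\usepackage{a4}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\newtheorem{examp}[propo]{Example}
\newtheorem{remar}[propo]{Remark}

\numberwithin{equation}{section}

\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GK}{\mathrm{GKdim}\,}
\newcommand{\fie}{\Bbbk}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\no}{\mathbb{N}_0}
\newcommand{\ndZ}{\mathbb{Z}}
\newcommand{\ndQ}{\mathbb{Q}}
\newcommand{\ndR}{\mathbb{R}}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subseteq}
\newcommand{\copr}{\varDelta}
\newcommand{\rs}{\boldsymbol{\Delta}}
\newcommand{\ydH}{{}^{H}_{H}\mathcal{YD}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
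\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}

\title[Root systems of Nichols algebras]{Root systems of Nichols algebras over arbitrary Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Nichols algebras of finite-dimensional semisimple Yetter-Drinfeld modules over any Hopf algebra with bijective antipode, in any characteristic. We show that not every finite Weyl groupoid comes from such a Nichols algebra. We also show that a Nichols algebra of finite Gelfand-Kirillov dimension with connected diagram of rank at least three has a finite Weyl groupoid. Both proofs use centralizers in the braided category and no classification results.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M=(M_1,\dots,M_\theta)$ be a tuple of finite-dimensional irreducible Yetter-Drinfeld modules over a Hopf algebra $H$ with bijective antipode, and let $\NA(M)$ be the Nichols algebra of their direct sum. The reflections of $M$ were introduced in \cite{AHS}, and Heckenberger and Schneider derived them from an isomorphism of braided categories in \cite{HSdual}. If all iterated reflections exist, they define a Weyl groupoid and a root system $\rs\sub\ndZ^\theta$. We consider two basic questions about this invariant. Which root systems occur, and when is the root system finite? We put no further condition on $H$ or on the base field.

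Our first main result, Theorem~\ref{theor:realization}, is that some finite root systems never occur. Write $abc$ for $(a,b,c)\in\ndZ^3$. The twelve vectors
\begin{align}\label{intro1}
100,\ 010,\ 110,\ 210,\ 310,\ 001,\ 101,\ 111,\ 211,\ 311,\ 321,\ 421
\end{align}
are the positive roots of a finite Weyl groupoid, but they are not the positive roots of any Nichols algebra over any Hopf algebra. The same holds for a root system with $25$ positive roots and the symmetry of the cube. Both examples violate a general necessary condition, which is given in Theorem~\ref{theor:obstruction}.

Finite Weyl groupoids were classified by Cuntz and Heckenberger \cite{CH3,CH}. There are infinitely many irreducible root systems in rank two, and $55$ in rank three. Those which occur for diagonal braidings in characteristic zero, and over non-abelian groups, are known from \cite{Hec,HV2,HV}; see \cite{Li} for rank two over twisted groups. More root systems occur over other Hopf algebras. Cuntz and Lentner \cite{CL} realized all finite root systems of rank greater than three, and some in rank three, over bosonizations of Nichols algebras. This left open whether every finite Weyl groupoid comes from a Nichols algebra. Theorem~\ref{theor:realization} answers this question in the negative.

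Our second main result, Theorem~\ref{theor:GK}, concerns finiteness. If $\theta\geq3$ and the diagram of $M$ is connected, then
\begin{align}\label{intro2}
\GK\NA(M)<\infty\quad\Longrightarrow\quad\text{all reflections exist and $\rs$ is finite.}
\end{align}
For diagonal braidings in characteristic zero, this implication was conjectured in all ranks by Andruskiewitsch, Angiono and Heckenberger \cite{AAH}, who proved it in rank two \cite{AAH2}. The remaining diagonal cases were settled by Angiono and Garc\'ia Iglesias \cite{AG3,AG}, with the help of the classification \cite{Hec} and of computer calculations. For general $H$ no such classification is available, and our proof of \eqref{intro2} does not need one.

The common tool is the notion of a centralizer in a braided category, as in M\"uger's work \cite{Mue}. Every root $\be$ carries an irreducible Yetter-Drinfeld module $X_\be$. The root system sometimes forces the double braiding of $X_\al$ and $X_\be$ to be trivial, and sometimes forces it to be non-trivial. Since centralizers are tensor subcategories, these requirements can contradict each other. Related orthogonality conditions, with respect to a Euclidean form, appear in \cite{DF,CM}; here there is no such form. For \eqref{intro2} we use in addition a factorization of the Hilbert series, which goes back to Kharchenko \cite{Kha} and to Gra\~na and Heckenberger \cite{GH}. It shows that polynomial growth allows only $O(\log n)$ roots of height at most $n$. We then exhaust the Weyl groupoid by finite sets, and estimate their boundaries from above and from below.

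We do not settle either question in rank two. Nor do we determine all root systems of rank three which occur: the condition in Theorem~\ref{theor:obstruction} is only shown to be necessary.

Throughout, $\fie$ is a field, and $\ydH$ is the category of left Yetter-Drinfeld modules over $H$, with braiding $c$. We let $I=\{1,\dots,\theta\}$, and $\al_1,\dots,\al_\theta$ is the standard basis of $\ndZ^\theta$. For $\ga=\sum_in_i\al_i$ we put $|\ga|=\sum_i|n_i|$. A vector in $\ndZ^\theta$ is \emph{primitive} if its coordinates have greatest common divisor $1$.

\section{Preliminaries on reflections and roots}\label{sec:prelim}

In this section we state the results on reflections which will be used, and fix our language for root systems. A general reference is \cite{HSbook}.

Let $\cF_\theta$ be the class of $\theta$-tuples of finite-dimensional irreducible objects in $\ydH$, and let $M\in\cF_\theta$. The Nichols algebra $\NA(M)$ is a $\ndZ^\theta$-graded Hopf algebra in $\ydH$ with $\deg M_i=\al_i$. For $J\sub I$ and $j\in I\setminus J$ we put
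\[
M_J=\bigoplus_{i\in J}M_i,\qquad W(J,j)=(\ad\NA(M_J))(M_j)=\bigoplus_{n\geq0}(\ad M_J)^n(M_j),
\]
where $\ad$ is the braided adjoint action. The tuple $M$ is \emph{$i$-finite} if for each $j\neq i$ there is a largest integer $m=m^M_{ij}$ with $(\ad M_i)^m(M_j)\neq0$. In this case the reflection $R_i(M)$ is defined by
\[
R_i(M)_i=M_i^*,\qquad R_i(M)_j=(\ad M_i)^{m^M_{ij}}(M_j)\quad\text{for }j\neq i.
\]

The next theorem is contained in \cite[Section 3]{AHS} and in \cite[Prop.\,8.6, Thm.\,8.9]{HSdual}.

\begin{theor}\label{theor:reflection}
Let $M\in\cF_\theta$.
\begin{enumerate}
\item Let $J\sub I$ and $j\in I\setminus J$, and let $K$ be the subalgebra generated by $W(J,j)$. Then $\NA(M_J\oplus M_j)\cong K\ot\NA(M_J)$ as $\ndZ^\theta$-graded vector spaces.
\item Let $M$ be $i$-finite. Then $R_i(M)\in\cF_\theta$ is $i$-finite with the same numbers $m_{ij}$, and $R_i^2(M)\cong M$. Give $R_i(M)_i$ the degree $-\al_i$, and $R_i(M)_j$ the degree $\al_j+m^M_{ij}\al_i$. Then for $K=\NA(M)^{\mathrm{co}\,\NA(M_i)}$ there are isomorphisms of $\ndZ^\theta$-graded vector spaces
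\[
\NA(M)\cong K\ot\NA(M_i),\qquad\NA(R_i(M))\cong K\ot\NA(M_i^*).
\]
\end{enumerate}
\end{theor}

Assume for the rest of this section that $M$ \emph{admits all reflections}, that is, all iterated reflections of $M$ are defined. We consider pairs $(\Pi,N)$, where $\Pi=(\ga_1,\dots,\ga_\theta)$ is a basis of $\ndZ^\theta$ and $N\in\cF_\theta$. We grade $\NA(N)$ by $\deg N_j=\ga_j$. The reflection of $(\Pi,N)$ at $\ga_i$ is $(\Pi',R_i(N))$, where
\begin{align}\label{eq:reflect}
\ga'_i=-\ga_i,\qquad\ga'_j=\ga_j+m^N_{ij}\ga_i\quad\text{for }j\neq i.
\end{align}
Let $\Pi_0=(\al_1,\dots,\al_\theta)$. We only consider pairs obtained from $(\Pi_0,M)$ by iterated reflections. Their first components are called \emph{bases}, and the members of the bases are the (real) \emph{roots}. The set $\rs$ of all roots is the \emph{root system} of $M$. It is finite if and only if the Weyl groupoid of $M$ is finite.

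A root is \emph{$\Pi$-positive} if it lies in $\no\Pi$, and \emph{$\Pi$-negative} if it lies in $-\no\Pi$. For $\Pi=\Pi_0$ we just say positive and negative. The following results are due to Heckenberger and Schneider; see \cite[Section 6]{HScoideal} and \cite[Chapter 14]{HSbook}.

\begin{theor}\label{theor:roots}
Let $(\Pi,N)$ and $(\Pi',N')$ be pairs as above.
\begin{enumerate}
\item Every root is $\Pi$-positive or $\Pi$-negative.
\item If the $j$-th member $\be$ of $\Pi'$ is $\Pi$-positive, then $N'_j$ is isomorphic to a subobject of the homogeneous component $\NA(N)_\be$.
\item If $\rs$ is finite, then $\NA(M)$ is isomorphic, as a graded vector space, to a tensor product with one factor for each positive root $\be$. This factor is $\NA(N'_j)$ for a pair $(\Pi',N')$ in which $\be$ is the $j$-th member of $\Pi'$.
\end{enumerate}
\end{theor}

If $\be$ in (2) is the $i$-th member of $\Pi$, then $\NA(N)_\be=N_i$, and hence $N'_j\cong N_i$. Thus each root $\be$ determines an irreducible object $X_\be$ up to isomorphism, and the tuple belonging to a base $\Pi$ is $(X_\ga)_{\ga\in\Pi}$. We call $X_\be$ the \emph{root module} of $\be$. Note that $X_{-\be}\cong X_\be^*$. From now on we regard bases as sets, unless we follow their members through a sequence of reflections.

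We collect some standard consequences of Theorem~\ref{theor:roots}\,(1).

\begin{lemma}\label{lem:bases}
Let $\Pi$ be a base.
\begin{enumerate}
\item Reflection at $\al\in\Pi$ changes the set of $\Pi$-positive roots only by replacing $\al$ with $-\al$. A base is determined by its set of positive roots.
\item One can pass from $\Pi$ to $\Pi_0$ by finitely many reflections at negative roots.
\item Let $J\sub\Pi$ and $E=\ndR J$. Starting from $\Pi$, reflect at $\Pi$-positive roots in $E$ as long as the current base contains one. The roots used are pairwise distinct. The process stops if and only if $\rs\cap E$ is finite, and then the last base $\Pi'$ satisfies $\Pi'\cap E=-J$.
\item Assume that $\rs$ is finite. Let $\al,\be$ be linearly independent roots such that every root in $\ndR\al+\ndR\be$ lies in $\pm(\ndR_{\geq0}\al+\ndR_{\geq0}\be)$. Then some base contains $\al$ and $\be$.
\end{enumerate}
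\end{lemma}

\begin{proof}
(1) A $\Pi$-positive root different from $\al$ has a positive coefficient at some $\ga\in\Pi\setminus\{\al\}$, since roots are primitive. By \eqref{eq:reflect} this coefficient does not change. The members of $\Pi$ are the roots on the extremal rays of the cone spanned by the $\Pi$-positive roots.

(2) By (1), only finitely many positive roots are $\Pi$-negative. If $\Pi\neq\Pi_0$, then $\Pi$ contains a negative root, and reflection at this root lowers their number.

(3) Each step makes one more $\Pi$-positive root in $E$ negative for the current base. The process stops exactly when this has happened to all of them.

(4) Let $P=\ndR\al+\ndR\be$. Choose a linear form $x_0$ which vanishes on $P$ and on no root outside $P$, and a linear form $x_1$ which is positive on $\al$ and $\be$. Let $x=x_0+\epsilon x_1$ with $\epsilon>0$ small. By reflecting repeatedly at roots on which $x$ is negative, we reach a base $\Pi'$ on which $x$ is positive. Then $x_0\geq0$ on $\Pi'$. Hence the roots in $P$ are linear combinations of $\Pi'\cap P$, and $\Pi'\cap P=\{\al,\be\}$.
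\end{proof}

\section{Centralizers of root modules}\label{sec:centralizers}

Let $Y,Z\in\ydH$. We say that $Y$ \emph{centralizes} $Z$ if $c_{Z,Y}c_{Y,Z}=\id_{Y\ot Z}$. This relation is symmetric. By the naturality of the braiding and the hexagon axioms, the class of objects centralized by $Y$ is closed under direct sums, tensor products, subobjects, quotients, and duals of finite-dimensional objects.

\begin{lemma}\label{lem:ad}
Let $M\in\cF_\theta$, $J\sub I$ and $j\in I\setminus J$.
\begin{enumerate}
\item Let $Z\sub\NA(M_J)$ be a subobject. If $(\ad M_j)(Z)=0$, then $M_j$ centralizes $Z$.
\item Let $i\neq j$. Then $(\ad M_j)(M_i)=0$ if and only if $M_j$ centralizes $M_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in M_j$ and $z\in Z$. Then $(\ad x)(z)$ is the image of $(\id-c)(x\ot z)$ under the multiplication. The component of its coproduct in $M_j\ot\NA(M_J)$ is $(\id-c^2)(x\ot z)$. This proves (1). The other implication in (2) holds since the relations of $\NA(M)$ in degree two form the kernel of $\id+c$.
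\end{proof}

The following cancellation property is the point where irreducibility is used.

\begin{lemma}\label{lem:cancel}
Let $M\in\cF_\theta$, $J\sub I$, $j\in I\setminus J$ and $\ga\in\al_j+\sum_{i\in J}\no\al_i$. Let $Z$ be a non-zero subobject of $\NA(M)_\ga$, and assume that $Y\in\ydH$ centralizes $M_J$. Then $Y$ centralizes $Z$ if and only if $Y$ centralizes $M_j$.
\end{lemma}

\begin{proof}
The quantum symmetrizer embeds $\NA(M)_\ga$ into the component of degree $\ga$ of the tensor algebra. This component is a finite direct sum of objects $A\ot M_j\ot A'$, where $A$ and $A'$ are tensor products of modules $M_i$ with $i\in J$. Hence if $Y$ centralizes $M_j$, then it centralizes $Z$.

Conversely, there is a non-zero morphism $Z\to A\ot M_j\ot A'$ for some $A,A'$. By rigidity it gives a non-zero morphism $A^*\ot Z\ot{}^*\!A'\to M_j$. This morphism is surjective, since $M_j$ is irreducible. Thus if $Y$ centralizes $Z$, then it centralizes $M_j$.
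\end{proof}

The \emph{diagram} of $M\in\cF_\theta$ is the graph with vertex set $I$ in which $i\neq j$ are joined if $M_i$ does not centralize $M_j$. We call $M$ \emph{connected} if its diagram is connected. The diagram of a base is the diagram of its tuple of root modules.

\begin{lemma}\label{lem:connected}
Assume that $M$ admits all reflections. Let $\Pi'$ be the reflection of a base $\Pi$ at $\al\in\Pi$, and let $\ga'\in\Pi'$ correspond to $\ga\in\Pi$.
\begin{enumerate}
\item Assume that $Y$ centralizes $X_\al$. Then $Y$ centralizes $X_\ga$ if and only if it centralizes $X_{\ga'}$.
\item The diagram of $\Pi$ is connected if and only if the diagram of $\Pi'$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\ga=\al$ we have $X_{\ga'}\cong X_\al^*$. For $\ga\neq\al$ apply Lemma~\ref{lem:cancel}.

(2) Let $\Pi$ be the disjoint union of $\Pi_1\ni\al$ and $\Pi_2$, with no edges between them. By Lemma~\ref{lem:ad}\,(2), the reflection fixes the members of $\Pi_2$. By (1), there are no edges between $\Pi_2$ and $\Pi'\setminus\Pi_2$. The claim follows, since $\Pi$ is the reflection of $\Pi'$ at $-\al$.
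\end{proof}

\begin{lemma}\label{lem:path}
Let $M\in\cF_\theta$, and let $i_0,\dots,i_s\in I$ be distinct. Assume that $i_k$ and $i_l$ are joined in the diagram if and only if $|k-l|=1$. Then
\[
(\ad M_{i_s})\cdots(\ad M_{i_1})(M_{i_0})\neq0.
\]
\end{lemma}

\begin{proof}
We use induction on $s$. Let $s\geq1$, and let $Z\neq0$ be the object defined by $i_0,\dots,i_{s-1}$. The module $M_{i_s}$ centralizes $M_{i_k}$ for $k<s-1$, but not $M_{i_{s-1}}$. By Lemma~\ref{lem:cancel} it does not centralize $Z$. Hence $(\ad M_{i_s})(Z)\neq0$ by Lemma~\ref{lem:ad}\,(1).
\end{proof}

\section{Root systems which do not come from Nichols algebras}\label{sec:realization}

Let $\rs$ be a finite spanning set of non-zero vectors in $\ndR^\theta$ such that $\rs\cap\ndR\al=\{\pm\al\}$ for all $\al\in\rs$. A \emph{plane} is a subspace $\langle\al,\be\rangle$ spanned by two linearly independent elements of $\rs$. Its \emph{order} is the number of pairs $\pm\ga\in\rs$ contained in it. We call $\be$ a \emph{neighbour} of $\al$ in this plane if $\ndR_{>0}\al+\ndR_{>0}\be$ contains no element of $\rs$. Thus $\al$ has two neighbours in each plane through $\al$.

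\begin{defin}\label{defin:closed}
A subset $C\sub\rs$ is \emph{closed} if it contains $\rs\cap P$ for every plane $P$ such that $C$ contains a basis of the lattice $\ndZ\rs\cap P$. For $\al\in\rs$, let $C(\al)$ be the smallest closed subset which contains all $\be\in\rs$ such that $\langle\al,\be\rangle$ is a plane of order two.
\end{defin}

\begin{theor}\label{theor:obstruction}
Assume that $M\in\cF_\theta$ admits all reflections and has a finite root system $\rs$. Let $\al\in\rs$. Then $C(\al)$ contains no neighbour of $\al$ in a plane of order at least three.
\end{theor}

\begin{proof}
Let $C$ be the set of all roots $\be$ such that $X_\al$ centralizes $X_\be$. Then $C=-C$.

We first show that $C$ is closed. Let $\be,\ga\in C$ be a basis of $\ndZ^\theta\cap P$, where $P$ is a plane. Let $\ga_0$ be the neighbour of $-\be$ in $P$ which lies on the same side of $\ndR\be$ as $\ga$. By Lemma~\ref{lem:bases}\,(4) there is a base $\Pi$ containing $\be$ and $\ga_0$. Let $N$ be its tuple. Since $\be,\ga$ and $\be,\ga_0$ are bases of the same lattice, $\ga=\ga_0+k\be$ for some $k\geq0$. By Theorem~\ref{theor:roots}\,(2), $X_\ga$ embeds into $\NA(N)_\ga$. Hence $\ga_0\in C$ by Lemma~\ref{lem:cancel}. Therefore $X_\al$ centralizes $\NA(X_\be\oplus X_{\ga_0})$. By Theorem~\ref{theor:roots}\,(2), this algebra contains $X_\delta$ for every $\Pi$-positive root $\delta\in P$. Thus $\rs\cap P\sub C$.

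Now let $-\be$ be a neighbour of $\al$ in a plane $P$. By Lemma~\ref{lem:bases}\,(4) there is a base $\Pi$ containing $\al$ and $\be$. We claim that $\be\in C$ if and only if $P$ has order two. If $\be\notin C$, then by Lemma~\ref{lem:ad}\,(2) and \eqref{eq:reflect} there is a root $\be+m\al$ with $m\geq1$. If $\be\in C$, then reflection at $\al$ and then at $\be$ leads to a base containing $-\al$ and $-\be$. All $\Pi$-positive roots in $P$ change sign under these two reflections. By Lemma~\ref{lem:bases}\,(1) there are only two such roots. This proves the claim.

It follows that $C(\al)\sub C$, and that $C$ contains no neighbour of $\al$ in a plane of order at least three.
\end{proof}

We will apply the following special case, which depends only on the incidences between roots and planes.

\begin{corol}\label{cor:forbidden}
In the situation of Theorem~\ref{theor:obstruction}, there are no roots $\al,\be,\ga,\delta$ such that
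\begin{enumerate}
\item $\langle\al,\be\rangle$ and $\langle\al,\ga\rangle$ are planes of order two,
\item $\langle\be,\ga\rangle$ is a plane of order three containing $\delta$, and
\item $\langle\al,\delta\rangle$ is a plane of order three.
\end{enumerate}
\end{corol}

\begin{proof}
Let $\mu,\mu'$ be linearly independent roots in a plane of order three. Then $\mu'$ or $-\mu'$ is a neighbour of $\mu$. In particular, $\mu,\mu'$ is a basis of the lattice in this plane by Lemma~\ref{lem:bases}\,(4). Hence (1) and (2) imply that $\pm\delta\in C(\al)$, and (3) contradicts Theorem~\ref{theor:obstruction}.
\end{proof}

Our examples can be verified without the classification in \cite{CH3}. Let $\rs$ be as at the beginning of this section. The hyperplanes $\ker\al$, $\al\in\rs$, cut the dual space into chambers. By a theorem of Cuntz \cite{Cun}, $\rs$ is the root system of a finite Weyl groupoid if all chambers are simplicial cones, and if for each chamber the elements of $\rs$ defining its walls generate the group $\ndZ\rs$.

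\begin{lemma}\label{lem:recognition}
Let $\theta=3$, and let $t_k$ be the number of planes of order $k$. Assume that
\begin{enumerate}
\item $\sum_k(3-k)t_k=3$, and
\item for each $\al\in\rs$ and each plane through $\al$, the sum of the two neighbours of $\al$ lies in $\ndZ\al$.
\end{enumerate}
Then $\rs$ is the root system of a finite Weyl groupoid.
\end{lemma}

\begin{proof}
The hyperplanes define a cell decomposition of the $2$-sphere with $2\sum_kt_k$ vertices and $e=2\sum_kkt_k$ edges. By Euler's formula it has $f=2+2\sum_k(k-1)t_k$ cells of dimension two, each with at least three edges. Condition (1) says that $2e=3f$. Hence all chambers are simplicial.

Let $\al,\be,\ga\in\rs$ be the inward normals of a chamber, and $-\al,\be',\ga'$ those of the adjacent chamber across $\ker\al$. With suitable numbering, $-\be$ and $\be'$ are the neighbours of $\al$ in $\langle\al,\be\rangle$, and similarly for $\ga$. By (2), $\be'-\be$ and $\ga'-\ga$ lie in $\ndZ\al$. Thus the normals of all chambers generate the same group. This group contains $\rs$, since each hyperplane is a wall of some chamber.
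\end{proof}

Condition (2) is trivial for planes of order two. In the examples, the positive roots in each plane are listed in cyclic order, so that (2) can be read off.

\begin{examp}\label{exa:12}
Let $\rs_{12}$ consist of the vectors \eqref{intro1} and their negatives. Its planes are the following.
\[
\begin{array}{c|l}
\text{order}&\text{planes}\\ \hline
5&\{100,310,210,110,010\}\\
4&\{100,311,211,111\},\ \{110,321,211,101\},\ \{210,421,211,001\}\\
3&\{100,101,001\},\ \{100,421,321\},\ \{110,111,001\},\ \{110,421,311\},\\
&\{210,311,101\},\ \{210,321,111\},\ \{010,111,101\},\ \{010,321,311\},\\
&\{310,311,001\},\ \{310,421,111\}\\
2&\{010,001\},\ \{010,211\},\ \{010,421\},\ \{310,101\},\\
&\{310,211\},\ \{310,321\},\ \{001,321\},\ \{101,421\}
\end{array}
\]
The list accounts for $10+18+30+8=\binom{12}{2}$ pairs, so it is complete. We have $\sum_k(3-k)t_k=8-3-2=3$, and condition (2) of Lemma~\ref{lem:recognition} holds. The roots
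\[
\al=001,\qquad\be=010,\qquad\ga=321,\qquad\delta=311
\]
satisfy (1)--(3) of Corollary~\ref{cor:forbidden}.
\end{examp}

\begin{examp}\label{exa:25}
Let $\rs_{25}$ be the union of the orbits of
\[
(2,0,0),\quad(1,1,1),\quad(2,2,0),\quad(3,1,1)
\]
under the group of signed permutations. It has $3+4+6+12=25$ pairs of elements. The table shows one plane from each orbit, a normal vector of it, and the size of the orbit. We write $\bar a$ for $-a$.
\[
\begin{array}{l|c|c}
\text{plane}&\text{normal}&\text{size}\\ \hline
\{200,311,111,022,\bar111,\bar311\}&01\bar1&6\\
\{200,220,020,\bar220\}&001&3\\
\{220,311,1\bar11,\bar1\bar31\}&1\bar1\bar2&12\\
\{220,022,\bar202\}&1\bar11&4\\
\{002,311,31\bar1\}&1\bar30&12\\
\{311,131,\bar220\}&11\bar4&12\\
\{311,02\bar2\}&2\bar3\bar3&12\\
\{311,\bar131\}&12\bar5&24
\end{array}
\]
These planes account for $90+18+72+12+36+36+12+24=\binom{25}{2}$ pairs. Hence there are no other planes, and no listed plane contains further elements. We obtain $\sum_k(3-k)t_k=36-15-18=3$. The planes of order $3$, $4$ and $6$ are root systems of type $A_2$, $B_2$ and $G_2$, so condition (2) of Lemma~\ref{lem:recognition} holds. Let
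\[
\al=311,\qquad\be=\bar131,\qquad\ga=\bar13\bar1,\qquad\delta=002.
\]
The planes $\langle\al,\be\rangle$, $\langle\al,\ga\rangle$, $\langle\be,\ga\rangle$ and $\langle\al,\delta\rangle$ have the normal vectors $12\bar5$, $2\bar1\bar5$, $310$ and $1\bar30$. Thus (1)--(3) of Corollary~\ref{cor:forbidden} are satisfied.
\end{examp}

\begin{theor}\label{theor:realization}
The sets $\rs_{12}$ and $\rs_{25}$ are root systems of finite Weyl groupoids of rank three. Let $H$ be any Hopf algebra with bijective antipode over any field, and assume that $M\in\cF_3$ admits all reflections. Then the root system of $M$ is linearly isomorphic neither to $\rs_{12}$ nor to $\rs_{25}$.
\end{theor}

\begin{proof}
Apply Lemma~\ref{lem:recognition} and Corollary~\ref{cor:forbidden} to Examples~\ref{exa:12} and~\ref{exa:25}.
\end{proof}

\begin{remar}
Adding $\pm320$ to $\rs_{12}$ gives the set of indivisible roots of the Lie superalgebra $G(3)$, which does come from a Nichols algebra of diagonal type. There the plane $\langle001,321\rangle$ has order three, and the argument above does not apply.
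\end{remar}

\section{Factorization of the Hilbert series}\label{sec:Hilbert}

In this section $M\in\cF_\theta$ is arbitrary. For a $\ndZ^\theta$-graded vector space $A$ with finite-dimensional components we write $\cH_A=\sum_\ga(\dim A_\ga)t^\ga$.

The next proposition also follows from the factorization by Lyndon words in \cite{GH}. We give a short proof by means of slopes. Subalgebras of the kind used here appear in \cite{AAH2}.

\begin{propo}\label{propo:factor}
There is a factorization $\cH_{\NA(M)}=\prod_\ga h_\ga(t^\ga)$, where $\ga$ runs over the primitive vectors in $\no^\theta$, and each $h_\ga$ is a power series in one variable with coefficients in $\no$ and constant term $1$.
\end{propo}

\begin{proof}
Let $B=\NA(M)$. Choose an additive map $f:\ndZ^\theta\to\ndR$ such that $f(\al_1),\dots,f(\al_\theta)$ are linearly independent over $\ndQ$. The \emph{slope} of a non-zero $\ga\in\no^\theta$ is $f(\ga)/|\ga|$. Two such vectors have the same slope if and only if they are proportional.

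Fix $s\in\ndR$. Let $B^{\geq}$, $B^{=}$ and $B^{>}$ be the sums of the components $B_\ga$ for which $f(\ga)-s|\ga|$ is non-negative, zero and positive, respectively. Define
\begin{align*}
K_s&=\{x\in B\mid\copr(x)\in B^{\geq}\ot B\},\\
K'_s&=\{x\in B\mid\copr(x)\in1\ot x+B^{>}\ot B\},
\end{align*}
and $D_s=K_s\cap B^{=}$. Then $K_s$ and $D_s$ are graded subalgebras of $B$ in $\ydH$, and $\copr(K_s)\sub K_s\ot B$ by coassociativity.

For $x\in K_s$ let $\lambda(x)$ be the component of $\copr(x)$ in $B^{=}\ot B$. In $(\id\ot\copr)\copr(x)$, the sum $\ga$ of the degrees of the first two factors satisfies $f(\ga)\geq s|\ga|$. Hence $(\id\ot\copr)\lambda(x)\in B^{=}\ot B^{\geq}\ot B$, and therefore
\[
\lambda(K_s)\sub D_s\ot K_s,\qquad\lambda(D_s)\sub D_s\ot D_s.
\]
The map $\lambda$ is coassociative and counital. It is an algebra map into the braided tensor product, since the projection $B^{\geq}\to B^{=}$ is multiplicative. Thus $D_s$ is a connected graded bialgebra in $\ydH$, hence a Hopf algebra, and $K_s$ is a left Hopf module over $D_s$. Its space of coinvariants is $K'_s$. By the fundamental theorem on Hopf modules in $\ydH$, multiplication is an isomorphism $D_s\ot K'_s\cong K_s$.

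Let $n\geq1$, and let $s_1<\dots<s_r$ be the slopes of the non-zero $\ga\in\no^\theta$ with $|\ga|\leq n$. In degrees $\ga$ with $|\ga|\leq n$ we have $K_{s_1}=B$, $K'_{s_l}=K_{s_{l+1}}$ for $l<r$, and $K'_{s_r}=\fie$. It follows that $\cH_B=\prod_s\cH_{D_s}$. The degrees of $D_s$ are multiples of a single primitive vector, which proves the claim.
\end{proof}

\begin{defin}\label{defin:thin}
Write $\log\cH_{\NA(M)}=\sum_\ga a(\ga)t^\ga$. Let $\Phi(M)$ be the set of all $\pm\ga$, where $\ga\in\no^\theta$ is primitive and $a(\ga)\neq0$. We call $M$ \emph{thin} if there is a constant $C>0$ such that
\begin{align}\label{eq:thin}
\#\{\ga\in\Phi(M)\mid|\ga|\leq n\}\leq C\log n\quad\text{for all }n\geq2.
\end{align}
\end{defin}

If $\ga$ is primitive, then $a(\ga)$ is the linear coefficient of $h_\ga$. Note that thinness does not depend on the choice of the norm on $\ndR^\theta$.

\begin{lemma}\label{lem:Phi}
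Let $M\in\cF_\theta$.
\begin{enumerate}
\item If $\GK\NA(M)<\infty$, then $M$ is thin.
\item Let $J\sub I$, $j\in I\setminus J$ and $\ga\in\al_j+\sum_{i\in J}\no\al_i$. Then $\ga\in\Phi(M)$ if and only if $W(J,j)_\ga\neq0$.
\item If $M$ is $i$-finite, then $\Phi(R_i(M))=\Phi(M)$, where $R_i(M)$ is graded as in Theorem~\ref{theor:reflection}\,(2).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be the number of $\ga\in\Phi(M)\cap\no^\theta$ with $|\ga|\leq n$. By Proposition~\ref{propo:factor}, the coefficients of $\cH_{\NA(M)}$ are at least as large as those of the product of the $1+t^\ga$ over these $\ga$. Hence the part of $\NA(M)$ of total degree at most $np$ has dimension at least $2^p$. Since $\NA(M)$ has polynomial growth, $2^p\leq C_0(np)^d$ with constants $C_0$ and $d$. This implies that $p=O(\log n)$.

(2) The vector $\ga$ is primitive. To compute $a(\ga)$ we may replace $\NA(M)$ by $\NA(M_J\oplus M_j)$. By Theorem~\ref{theor:reflection}\,(1), the part of the logarithm of its Hilbert series which is linear in $t^{\al_j}$ is $\cH_{W(J,j)}$.

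(3) By Theorem~\ref{theor:reflection}\,(2), the logarithms of $\cH_{\NA(M)}$ and $\cH_{\NA(R_i(M))}$ both agree with $\log\cH_K$ outside $\ndZ\al_i$. Moreover, $\pm\al_i$ belong to both sets.
\end{proof}

\begin{corol}\label{cor:thin}
Let $M$ be thin. Then $M$ admits all reflections. Let $\Pi$ be a base, and $\Phi=\Phi(M)$.
\begin{enumerate}
\item $\rs\sub\Phi$. If $J\sub\Pi$ and $\ga\in\Pi\setminus J$, then $\ga+\ndZ J$ contains only finitely many roots.
\item If reflection at $\al\in\Pi$ replaces $\ga\in\Pi\setminus\{\al\}$ by $\ga+m\al$, then $\ga+k\al\in\Phi$ for $0\leq k\leq m$.
\item If $\ga_0,\dots,\ga_s$ is a shortest path between two vertices of the diagram of $\Pi$, then $\ga_k+\ga_{k+1}+\dots+\ga_l\in\Phi$ for all $0\leq k\leq l\leq s$.
\end{enumerate}
\end{corol}

\begin{proof}
If $W(J,j)$ were infinite-dimensional, then $(\ad M_J)^n(M_j)\neq0$ for all $n$. By Lemma~\ref{lem:Phi}\,(2), $\Phi$ would contain an element of every norm $n\geq1$, contrary to \eqref{eq:thin}. Hence all $W(J,j)$ are finite-dimensional, and $M$ is $i$-finite for all $i$. By Lemma~\ref{lem:Phi}\,(3), $R_i(M)$ is thin again. By induction, $M$ admits all reflections, and the tuple $N$ of any base is thin with $\Phi(N)=\Phi$.

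Now (1) and (2) follow from Lemma~\ref{lem:Phi}\,(2) for $N$. For (3) we use in addition Lemma~\ref{lem:path}.
\end{proof}

\section{An application to the Gelfand-Kirillov dimension}\label{sec:GK}

We now prove \eqref{intro2}. Throughout this section, up to Theorem~\ref{theor:GK}, we assume that $M\in\cF_\theta$ is thin and connected. By Corollary~\ref{cor:thin} and Lemma~\ref{lem:connected}, $M$ admits all reflections, and all bases have connected diagrams. A \emph{flat of corank $r$} of a base $\Pi$ is a subspace of $\ndR^\theta$ spanned by $\theta-r$ members of $\Pi$.

\begin{lemma}\label{lem:flats}
A flat of positive corank contains only finitely many roots.
\end{lemma}

\begin{proof}
Otherwise choose a base $\Pi=(\ga_1,\dots,\ga_\theta)$ and a proper subset $J\sub I$ such that the span $E$ of the $\ga_i$, $i\in J$, contains infinitely many roots. We may assume that $\#J$ is minimal among all such choices. By Lemma~\ref{lem:bases}\,(3) there is an infinite sequence of bases
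\[
\Pi^k=(\ga^k_1,\dots,\ga^k_\theta),\qquad k\geq0,\qquad\Pi^0=\Pi,
\]
such that $\Pi^k$ is the reflection of $\Pi^{k-1}$ at a $\Pi$-positive root $\be_k=\ga^{k-1}_{i_k}$ with $i_k\in J$, and the $\be_k$ are pairwise distinct. Every $i\in J$ occurs infinitely often among the $i_k$. For otherwise almost all $\be_k$ would lie in a flat of smaller dimension.

Let $j\in I\setminus J$. Then $\ga_j^k-\ga_j^{k-1}\in\no\be_k$ for all $k$. By Corollary~\ref{cor:thin}\,(1), the sequence $(\ga^k_j)_k$ is eventually constant. Choose $l$ such that $\ga_j^k=\ga_j^l$ for all $k\geq l$ and all $j\in I\setminus J$.

Fix $j\in I\setminus J$, and let $Y$ be the root module of $\ga^l_j$. By Lemma~\ref{lem:ad}\,(2), $Y$ centralizes $X_{\be_k}$ for all $k>l$. Let $i\in J$, and choose $k>l$ with $i_k=i$. Then $Y$ centralizes the root module of $\ga_i^{k-1}$. By repeated use of Lemma~\ref{lem:connected}\,(1), it centralizes the root module of $\ga^l_i$. Thus the diagram of $\Pi^l$ has no edges between $J$ and $I\setminus J$, a contradiction.
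\end{proof}

\begin{defin}
For $n\geq1$, let $\cS_n$ be the set of bases $\Pi$ such that $|\be|\leq n$ for all positive roots $\be$ which are $\Pi$-negative. A base in $\cS_n$ is \emph{outer} if it contains a root $\be$ with $|\be|>n$. Let $b_n$ be the number of outer bases in $\cS_n$.
\end{defin}

By Lemma~\ref{lem:bases}\,(1), the set $\cS_n$ is finite, and every base lies in $\cS_n$ for all large $n$. Moreover, if $\Pi\in\cS_n$, $\al\in\Pi$ and $|\al|\leq n$, then the reflection of $\Pi$ at $\al$ lies in $\cS_n$. The next two propositions give an upper and a lower bound for $b_n$.

\begin{propo}\label{propo:upper}
The sequence $(b_n)_{n\geq1}$ has a bounded infinite subsequence.
\end{propo}

\begin{proof}
Let $\Phi=\Phi(M)$, and let $C$ be as in \eqref{eq:thin}. Choose an integer $R\geq2$ so large that
\[
R-1>d,\qquad\text{where }d=C\log\rho+1\text{ and }\rho=2^\theta\theta R.
\]
By \eqref{eq:thin} there are infinitely many $k\geq1$ such that the set
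\[
\cW=\{\ga\in\Phi\mid\rho^k<|\ga|\leq\rho^{k+1}\}
\]
has at most $d$ elements. Fix such a $k$, and let $n=2^\theta\rho^k$. Then $\cW$ consists of all $\ga\in\Phi$ with $2^{-\theta}n<|\ga|\leq\theta Rn$. We show that $b_n\leq(d+d^2)^\theta$.

We first claim that
\begin{align}\label{eq:bound}
|\ga|\leq Rn\quad\text{for all }\Pi\in\cS_n\text{ and }\ga\in\Pi.
\end{align}
By Lemma~\ref{lem:bases}\,(2) we can pass from $\Pi$ to $\Pi_0$ by reflections at negative roots. A negative root in a base of $\cS_n$ has norm at most $n$. Hence all bases on the way lie in $\cS_n$, and all roots used have norm at most $n$. We follow $\ga$ through these reflections, and insert the intermediate vectors from Corollary~\ref{cor:thin}\,(2). This gives a sequence in $\Phi$ from $\ga$ to a vector of norm $1$, in which the norms of consecutive terms differ by at most $n$. If $|\ga|>Rn$, then the sequence of norms meets each of the intervals $(ln,(l+1)n]$ with $1\leq l\leq R-1$. Thus $\#\cW\geq R-1>d$, which is impossible. This proves \eqref{eq:bound}.

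Now let $\Pi\in\cS_n$ be outer, let $\be\in\Pi$ with $|\be|>n$, and let $\ga\in\Pi$. Choose a shortest path $\be=\ga_0,\ga_1,\dots,\ga_s=\ga$ in the diagram of $\Pi$. Then $s<\theta$. By Corollary~\ref{cor:thin}\,(3) and \eqref{eq:bound}, every sum of consecutive vertices of this path lies in $\Phi$ and has norm at most $\theta Rn$.

We define such sums $\tau_0,\dots,\tau_s$, where $\tau_l$ ends with $\ga_l$ and $|\tau_l|>2^{-l}n$. Let $\tau_0=\be$. If $\tau_{l-1}$ is given, then
\[
|\tau_{l-1}|\leq|\tau_{l-1}+\ga_l|+|\ga_l|.
\]
Hence one of $\tau_{l-1}+\ga_l$ and $\ga_l$ has norm greater than $2^{-l}n$, and we take it as $\tau_l$. All $\tau_l$ belong to $\cW$, and $\ga=\tau_s$ or $\ga=\tau_s-\tau_{s-1}$.

Thus every outer base is contained in the set of elements of $\cW$ and their differences. This set has at most $d+d^2$ elements.
\end{proof}

\begin{propo}\label{propo:lower}
Assume that $\theta\geq3$ and that $\rs$ is infinite. Then $b_n\to\infty$ for $n\to\infty$.
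\end{propo}

\begin{proof}
Let $F$ be a flat of corank two of some base. We claim that for all large $n$, some outer base in $\cS_n$ has a flat of corank one containing $F$.

Let $\cT$ be the set of bases in $\cS_n$ of which $F$ is a flat. For large $n$ it is not empty. Assume that the claim fails for such an $n$. Let $F^\perp$ be the two-dimensional space of linear forms vanishing on $F$. For $\Pi\in\cT$ with $\Pi\setminus F=\{\be,\ga\}$ we consider the sector
\[
\sigma(\Pi)=\{x\in F^\perp\mid x(\be)\geq0,\ x(\ga)\geq0\}.
\]
Let $E=F+\ndR\be$. By assumption, no base in $\cS_n$ with flat $E$ is outer. Hence the set of these bases is stable under reflections at roots in $E$. By Lemma~\ref{lem:flats} and Lemma~\ref{lem:bases}\,(3), it contains a base $\Pi'$ obtained from $\Pi$ by such reflections, with $\Pi'\cap E=-(\Pi\cap E)$. Then $\Pi'\in\cT$, and $\Pi'\setminus F=\{-\be,\ga'\}$ with $\ga'\in\ga+E$. Thus $\sigma(\Pi)$ and $\sigma(\Pi')$ share the half-line given by $x(\be)=0$ and $x(\ga)\geq0$, and they lie on different sides of it.

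The same holds with $\be$ and $\ga$ interchanged. Hence the union of the finitely many sectors $\sigma(\Pi)$, $\Pi\in\cT$, meets $F^\perp\setminus\{0\}$ in an open and closed subset. So the sectors cover $F^\perp$. Let $\delta$ be a positive root not in $F$. Choose $x\in F^\perp$ with $x(\delta)<0$, and $\Pi\in\cT$ with $x\in\sigma(\Pi)$. Then $x\geq0$ on $\Pi$. Hence $\delta$ is $\Pi$-negative, and $|\delta|\leq n$. Since $F$ contains only finitely many roots, $\rs$ is finite. This contradiction proves the claim.

Since $\theta\geq3$, every root lies in a flat of corank two. By Lemma~\ref{lem:flats} there are infinitely many such flats. Let $F_1,\dots,F_r$ be distinct ones. A flat of corank one containing two of them is their sum, so there are only finitely many flats $E$ of this kind.

Each of these $E$ is a flat of only finitely many bases $\Pi$. Indeed, $E$ contains finitely many roots, and the $\Pi$-positive roots are determined by $\Pi\cap E$ and by the side of $E$ on which the remaining member of $\Pi$ lies. For large $n$, none of these finitely many bases is outer.

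By the claim, for large $n$ the outer bases in $\cS_n$ therefore have at least $r$ distinct flats of corank one. A base has $\theta$ flats of corank one, and hence $b_n\geq r/\theta$. Since $r$ was arbitrary, the proposition follows.
\end{proof}

\begin{theor}\label{theor:GK}
Let $H$ be a Hopf algebra with bijective antipode over any field. Let $\theta\geq3$, and let $M\in\cF_\theta$ be connected. Then the following are equivalent.
\begin{enumerate}
\item $\GK\NA(M)<\infty$.
\item $M$ admits all reflections, its Weyl groupoid is finite, and $\GK\NA(X_\be)<\infty$ for all positive roots $\be$.
\end{enumerate}
\end{theor}

\begin{proof}
Assume (1). By Lemma~\ref{lem:Phi}\,(1), $M$ is thin, and by Corollary~\ref{cor:thin} it admits all reflections. If $\rs$ were infinite, then Propositions~\ref{propo:upper} and~\ref{propo:lower} would contradict each other. Hence $\rs$ is finite.

Whenever $M$ admits all reflections and $\rs$ is finite, Theorem~\ref{theor:roots}\,(3) gives an isomorphism $\NA(M)\cong\bigotimes_\be\NA(X_\be)$ of graded vector spaces, where $\be$ runs over the positive roots and $\deg X_\be=\be$. A finite tensor product of connected graded algebras has polynomial growth if and only if each factor has. This proves both implications.
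\end{proof}

\begin{remar}
(1) Theorem~\ref{theor:GK} applies to each connected component of the diagram which has at least three vertices. Thus for any $H$, the question whether finite Gelfand-Kirillov dimension implies a finite Weyl groupoid is reduced to rank two. For diagonal braidings in characteristic zero, the theorem of \cite{AG} follows in this way from the case treated in \cite{AAH2}.

(2) In the situation of Theorem~\ref{theor:GK}, the root system of a Nichols algebra of finite Gelfand-Kirillov dimension belongs to the list in \cite{CH}, and it satisfies the condition of Theorem~\ref{theor:obstruction}. In particular, it is neither $\rs_{12}$ nor $\rs_{25}$.

(3) The assumption $\theta\geq3$ is used only in Proposition~\ref{propo:lower}. That proposition is false in rank two, where $b_n\leq2$ for all $n$.
\end{remar}

\begin{thebibliography}{99}

\bibitem{AAH}
N.~Andruskiewitsch, I.~Angiono, and I.~Heckenberger, \emph{On finite GK-dimensional Nichols algebras over abelian groups}, Mem. Amer. Math. Soc. \textbf{271} (2021), no.~1329.

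\bibitem{AAH2}
N.~Andruskiewitsch, I.~Angiono, and I.~Heckenberger, \emph{On finite GK-dimensional Nichols algebras of diagonal type}, Contemp. Math. \textbf{728} (2019), 1--23.

\bibitem{AHS}
N.~Andruskiewitsch, I.~Heckenberger, and H.-J. Schneider, \emph{The Nichols algebra of a semisimple Yetter-Drinfeld module}, Amer. J. Math. \textbf{132} (2010), 1493--1547.

\bibitem{AG3}
I.~Angiono and A.~Garc\'ia Iglesias, \emph{On finite GK-dimensional Nichols algebras of diagonal type: rank 3 and Cartan type}, Publ. Mat. \textbf{67} (2023).

\bibitem{AG}
I.~Angiono and A.~Garc\'ia Iglesias, \emph{Finite GK-dimensional Nichols algebras of diagonal type and finite root systems}, arXiv:2212.08169.

\bibitem{Cun}
M.~Cuntz, \emph{Crystallographic arrangements: Weyl groupoids and simplicial arrangements}, Bull. Lond. Math. Soc. \textbf{43} (2011), 734--744.

\bibitem{CH3}
M.~Cuntz and I.~Heckenberger, \emph{Finite Weyl groupoids of rank three}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1369--1393.

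\bibitem{CH}
M.~Cuntz and I.~Heckenberger, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. \textbf{702} (2015), 77--108.

\bibitem{CL}
M.~Cuntz and S.~Lentner, \emph{A simplicial complex of Nichols algebras}, Math. Z. \textbf{285} (2017), 647--683.

\bibitem{CM}
M.~Cuntz and B.~M\"uhlherr, \emph{A classification of generalized root systems}, Arch. Math. \textbf{123} (2024).

\bibitem{DF}
I.~Dimitrov and R.~Fioresi, \emph{Generalized root systems}, Trans. Amer. Math. Soc. Ser. B \textbf{11} (2024).

\bibitem{GH}
M.~Gra\~na and I.~Heckenberger, \emph{On a factorization of graded Hopf algebras using Lyndon words}, J. Algebra \textbf{314} (2007), 324--343.

\bibitem{Hec}
I.~Heckenberger, \emph{Classification of arithmetic root systems}, Adv. Math. \textbf{220} (2009), 59--124.

\bibitem{HScoideal}
I.~Heckenberger and H.-J. Schneider, \emph{Right coideal subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid}, Israel J. Math. \textbf{197} (2013), 139--187.

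\bibitem{HSdual}
I.~Heckenberger and H.-J. Schneider, \emph{Yetter-Drinfeld modules over bosonizations of dually paired Hopf algebras}, Adv. Math. \textbf{244} (2013), 354--394.

\bibitem{HSbook}
I.~Heckenberger and H.-J. Schneider, \emph{Hopf algebras and root systems}, Math. Surveys Monogr., vol.~247, Amer. Math. Soc., 2020.

\bibitem{HV2}
I.~Heckenberger and L.~Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. \textbf{19} (2017), 1977--2017.

\bibitem{HV}
I.~Heckenberger and L.~Vendramin, \emph{A classification of Nichols algebras of semisimple Yetter-Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. \textbf{19} (2017), 299--356.

\bibitem{Kha}
V.~Kharchenko, \emph{A quantum analog of the Poincar\'e-Birkhoff-Witt theorem}, Algebra and Logic \textbf{38} (1999), 259--276.

\bibitem{Li}
B.~Li, \emph{Classification of finite-dimensional Nichols algebras of rank two in twisted Yetter-Drinfeld categories}, arXiv:2609.09812.

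\bibitem{Mue}
M.~M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. \textbf{87} (2003), 291--308.

\end{thebibliography}

\end{document}
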